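\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{introquestion}[introthm]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Universality for nef cones of Fano manifolds}
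\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove the converse to Mori's cone theorem for Fano manifolds: up to rational linear isomorphism, every strictly convex rational polyhedral cone of full dimension is the nef cone of a smooth Fano variety. The anticanonical ray can be prescribed as well. In particular, the number of extremal rays of a Fano manifold is unbounded already in Picard number three. The same cones appear as nef cones of Calabi--Yau manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent Mori's cone theorem implies that the nef cone of a Fano manifold is rational polyhedral \cite{Mori82}. Its faces index the contractions of the manifold \cite[Theorem~3.7]{KM}, which makes it a principal tool of classification \cite{MoriMukai}.

The cone is subject to strong constraints in several situations. In each dimension only finitely many cones occur, because Fano manifolds are bounded \cite{KMM} and their nef cones are constant in smooth families \cite{Wisniewski}. A smooth projective toric variety of Picard number three has at most five extremal rays, whatever its dimension \cite{Batyrev}. If every elementary contraction of a Fano manifold is of fibre type then the nef cone is simplicial; this recent theorem \cite[Theorem~7.2]{EFGMSWW} answers a question of Starr.

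\subsection{Universality} Which cones, then, are nef cones of Fano manifolds? Call a cone \textbf{proper} if it is rational polyhedral, strictly convex and of full dimension. The nef cone of a Fano manifold is proper, and contains the anticanonical class in its interior. We show that there are no further restrictions.

\begin{introthm}[Theorem~\ref{thm: Fano}] \label{intro: Fano} Let $\sigma \subseteq \R^r$ be a proper cone and let $\rho$ be a rational ray through its interior. There is a Fano manifold $X$ and an isomorphism $N^1(X)_\Q \cong \Q^r$ under which
\[ \Nef(X) = \sigma, \qquad -K_X \in \rho. \]
If $\rho$ is not prescribed, such an $X$ exists in every sufficiently large dimension.
\end{introthm}

The construction also covers the other two signs of the canonical class.

\begin{introthm}[Theorem~\ref{thm: CY}] \label{intro: CY} Up to rational linear isomorphism, every proper cone is the nef cone of a Calabi--Yau manifold, and of a canonically polarised manifold, in every sufficiently large dimension.
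\end{introthm}

The manifold $X$ is a complete intersection in a toric tower of projective bundles $Z$. It is easy to build a tower with one curve for each generator of the dual cone $\sigma^\vee$. The trouble is that the coordinates introduced for different generators combine, and produce further toric strata whose curves lie outside $\sigma^\vee$. We use the equations of $X$ to avoid these strata.

Each equation makes the anticanonical class less positive. We compensate by repeating one coordinate many times at each stage of the tower. This enlarges the unwanted strata, so it only helps if they can be avoided with a number of equations that is \emph{independent} of the number of repetitions. We therefore need each unwanted stratum to carry a nowhere-vanishing monomial, of suitably positive degree, which involves none of the repeated coordinates.

We record these requirements in a combinatorial object called a ``vocabulary'' (Definition~\ref{def: vocabulary}), and show that a vocabulary produces manifolds with the correct nef cone (Proposition~\ref{prop: geometry}). The main work is to find one. We put the generators of $\sigma^\vee$ in echelon form (Lemma~\ref{lem: echelon}), thicken them to linear subspaces which are separated by hyperplanes (Proposition~\ref{prop: sections}), and use these hyperplanes to define the degrees of the coordinates (Theorem~\ref{thm: vocabulary}).

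\subsection{Extremal rays} By boundedness, the dimension in Theorem~\ref{intro: Fano} must depend on the cone. For a family of polygons we give a polynomial estimate.

\begin{introthm}[Theorem~\ref{thm: polygons}] \label{intro: polygons} For every $k \geqslant 4$ there is a Fano manifold of Picard number three and dimension $O(k^4)$ with exactly $k$ extremal rays.
\end{introthm}

We know of no earlier examples of Fano manifolds with fixed Picard number and unboundedly many extremal rays. For $k \geqslant 6$ these manifolds cannot be toric.

\subsection{Lattices} Theorem~\ref{intro: Fano} prescribes the cone and its rational structure. The Picard group is identified with a finite-index sublattice of $\Z^r$, which in general we do not control. We do control it for cones whose generators are already in echelon form (Theorem~\ref{thm: integral}), and this has the following consequence. A \textbf{toric monoid} is the monoid of lattice points of a proper cone.

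\begin{introthm}[Theorem~\ref{thm: monoids}] \label{intro: monoids} Every toric monoid is the monoid of nef line bundles on the target of an elementary contraction of a Fano manifold.
\end{introthm}

The remaining integral question is not settled here.

\begin{introquestion} Is every toric monoid the monoid of nef line bundles on a Fano manifold?
\end{introquestion}

\subsection{Context} Our examples rely on the failure of the weak Lefschetz principle for nef cones: $X$ and $Z$ have the same Picard group, but $X$ typically has a larger nef cone. This failure was exhibited in \cite{HLW,Szendroi}; see also \cite{Ottem}. Reading off nef classes from the toric strata which a subvariety meets is an established technique \cite{BerchtoldHausen,GibneyMaclagan}, and has been used to classify Fano fourfolds of Picard number two with a general hypersurface Cox ring \cite{HLM}. Here we run it backwards, starting from the cone.

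Two other ingredients are familiar. Complete intersections which avoid a bad locus of the ambient space go back to Mori's weighted complete intersections \cite{Mori75}. Controlling the Picard group through the codimension of the unstable locus is in the spirit of \cite{Jow,ArtebaniLaface}. The new ingredient is the construction of vocabularies in Section~\ref{sec: universality}.

\subsection*{Notation} We work over $\CC$. A manifold is a smooth connected projective variety. Throughout, $N$ is a lattice of rank $r \geqslant 1$ with dual lattice $M$. We write $C \subseteq N_\R$ for a proper cone, which will become the cone of curves, and $\sigma = C^\vee \subseteq M_\R$ for its dual.

\section{Preliminaries}

\noindent In this section we define vocabularies and explain how they give rise to manifolds. We use \cite{CLS} as a reference for toric varieties.

\subsection{Presentations of cones} Fix an ordered basis $f_1,\ldots,f_r$ of $N$, with dual basis $e_1,\ldots,e_r$. For $0 \leqslant l \leqslant r$ put
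\[ N_l = \Z f_1 + \cdots + \Z f_l, \qquad M_l = \Z e_1 + \cdots + \Z e_l, \]
and let $\pi_l \colon N \to N_l$ be the coordinate projection. Thus $M_l$ consists of the functionals which factor through $\pi_l$. Linear maps are extended to real coefficients without change of notation.

\begin{definition} A vector $u \in N$ is \textbf{monic of level $k$} if $\pi_k(u) = f_k$. In this case we write $k(u)=k$. An \textbf{echelon presentation} of $C$ consists of an ordered basis of $N$ and a finite set $U$ of monic vectors which generates $C$ as a cone and contains a vector of each level $1,\ldots,r$.
\end{definition}

Fix an echelon presentation and put $C_l = \pi_l(C)$. For $l \geqslant 1$ this cone is generated by $f_l$ and the vectors $\pi_l(u)$ with $u \in U$ and $k(u)<l$. We call these its \textbf{standard generators}. The first non-zero coordinate of any non-zero element of $C_l$ is positive, so $C_l$ is a proper cone in $(N_l)_\R$. Set
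\[ \sigma_l^\circ = \{ D \in (M_l)_\R : D > 0 \text{ on } C_l \setminus 0 \}. \]
Membership of $\sigma_l^\circ$ can be tested on the standard generators, and $\sigma^\circ = \sigma_r^\circ$ is the interior of $\sigma$.

\begin{lemma} \label{lem: large t} Let $1 \leqslant l < r$.
\begin{enumerate}
\item If $\gamma \in C_l$ then $\gamma + t f_{l+1} \in C_{l+1}$ for all $t \gg 0$.
\item If $\alpha \in \sigma_l^\circ$ and $\beta \in e_{l+1} + M_l$ then $\beta + t\alpha \in \sigma_{l+1}^\circ$ for all $t \gg 0$.
\end{enumerate}
\end{lemma}

\begin{proof} For (1), the vector $\gamma$ has a lift to $C_{l+1}$, and $f_{l+1} \in C_{l+1}$. For (2), the functional $\beta+t\alpha$ takes the value $1$ on $f_{l+1}$, while $\alpha$ is positive on the other standard generators of $C_{l+1}$.
\end{proof}

\subsection{Vocabularies} An \textbf{alphabet} consists of finite sets $A_1,\ldots,A_r$ of letters, each with a distinguished \textbf{blank} letter $*$, together with a \textbf{degree}
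\[ d_{l,a} \in e_l + M_{l-1} \]
for every $a \in A_l$. A \textbf{word} of length $l$ is a sequence $w=(w_1,\ldots,w_l)$ with $w_i \in A_i$. The empty word is allowed. The degrees $d_{1,w_1},\ldots,d_{l,w_l}$ form a basis of $M_l$, and we denote the dual basis of $N_l$ by
\[ \gamma_1(w),\ldots,\gamma_l(w). \]
So for every $D \in (M_l)_\R$ we have
\begin{equation} \label{eqn: expansion} D = \sum_{i=1}^l D(\gamma_i(w)) \, d_{i,w_i}. \end{equation}

\begin{definition} \label{def: vocabulary} Consider an alphabet and a set of words, called \textbf{admissible}, which is closed under taking prefixes and contains the blank word $(*,\ldots,*)$ of length $r$. A word is \textbf{forbidden} if it is not admissible but all its proper prefixes are. These data form a \textbf{vocabulary} for the echelon presentation if the following hold.
\begin{enumerate}
\item[(V1)] If $w$ is admissible of length $l$ then $\gamma_i(w) \in C_l$ for all $i$.
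\item[(V2)] If $w$ is forbidden of length $l$ then some non-negative rational combination of the degrees $d_{i,w_i}$ with $w_i \neq *$ belongs to $\sigma_l^\circ$.
\item[(V3)] For every $u \in U$ and $l > k(u)$ there is a letter $a \in A_l$ with $d_{l,a}(u)=0$.
\end{enumerate}
\end{definition}

Condition (V1) will make the classes in $\sigma$ nef, (V2) will supply the equations, and (V3) will supply the extremal curves. The blank letters correspond to the repeated coordinates.

\subsection{Towers of projective bundles} \label{sec: towers} Fix an alphabet and integers $n_1,\ldots,n_r \geqslant 2$. Attach $n_l$ variables $x_l = (x_{l,1},\ldots,x_{l,n_l})$ to the blank letter of $A_l$, and a single variable to each other letter of $A_l$. We say that these variables have level $l$, and give each the degree of its letter.

Let $V$ be the affine space with all these coordinates. The grading defines an action of the torus $T = \Spec \CC[M]$ on $V$. Let $V^\circ \subseteq V$ be the open set where at least one variable of each level is non-zero. The degrees of a word of length $r$ form a basis of $M$, so $T$ acts freely on $V^\circ$. Taking the quotient one level at a time exhibits
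\[ Z = V^\circ / T \]
as an iterated projectivisation of direct sums of line bundles. In particular $Z$ is a smooth projective toric variety, and $V^\circ \to Z$ is a $T$-torsor.

For $D \in M$ let $\OO(D)$ be the line bundle on $Z$ whose local sections are the functions of degree $D$. The anticanonical bundle of $Z$ corresponds to the sum of the degrees of all the variables \cite[Theorem~8.2.3]{CLS}.

\subsection{Complete intersections} We will compute Picard groups using two standard facts.
\begin{enumerate}
\item[(F1)] A Noetherian local complete intersection ring is factorial if its localisations at all primes of height at most $3$ are factorial \cite[Expos\'e~XI, Corollaire~3.14]{SGA2}.
\item[(F2)] If $R$ is a finitely generated, non-negatively graded normal domain with $R_0=\CC$, then its class group equals that of its localisation at the homogeneous maximal ideal \cite[Corollary~10.3]{Fossum}.
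\end{enumerate}

\begin{proposition} \label{prop: geometry} Fix a vocabulary with $c$ forbidden words. There exist $\delta \in M$ and $b \in \Z$ with the following property. Whenever $n_1,\ldots,n_r \geqslant c+5$, the tower $Z$ contains a smooth connected complete intersection $X$ such that:
\begin{enumerate}
\item the map $D \mapsto \OO_X(D)$ gives isomorphisms $M \cong \Pic(X)$ and $M_\R \cong N^1(X)_\R$;
\item $\Nef(X) = \sigma$, and every nef line bundle on $X$ is globally generated;
\item $-K_X = \delta + \sum_l n_l \, d_{l,*}$ and $\dim X = b + \sum_l n_l$.
\end{enumerate}
Moreover, given $D_0 \in \sigma^\circ \cap M$, we can choose $X$ to contain a smooth connected divisor $X_0$ of class $D_0$ which also satisfies \textup{(1)} and \textup{(2)}.
\end{proposition}

\begin{proof} \emph{Step 1: the equations.} Let $D \in M_l$ be non-negative on $C_l$. Choose an admissible word $w$ of length $l$, and a variable $z_i$ attached to each letter $w_i$. By (V1) and \eqref{eqn: expansion}, the product
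\[ \prod_{i=1}^l z_i^{D(\gamma_i(w))} \]
is a monomial of degree $D$. We call it an \textbf{admissible monomial} of length $l$. If $D \in \sigma_l^\circ$ then all $l$ exponents are positive.

Now let $w$ be a forbidden word of length $l$. Clearing denominators in (V2) gives a monomial $m_w$, in the variables attached to the non-blank letters of $w$, whose degree $D_w$ belongs to $\sigma_l^\circ$. We fix $m_w$ independently of $n_1,\ldots,n_r$. Let $F_w$ be a general linear combination of $m_w$ and all admissible monomials of length $l$ and degree $D_w$. We call $F_w$ an equation of length $l$. It involves only variables of level at most $l$.

Let $\widehat{X} \subseteq V$ be the subscheme defined by the $F_w$, and set
\[ X = (\widehat{X} \cap V^\circ)/T \subseteq Z. \]
This is closed in $Z$, hence projective. To define $X_0$ we add one more equation of length $r$, namely a general combination of the admissible monomials of length $r$ and degree $D_0$. Steps~2--4 apply equally to $X$ and $X_0$. We write them for $X$, and let $c' \in \{c,c+1\}$ be the number of equations, so that $n_l \geqslant c'+4$.

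\smallskip
\emph{Step 2: smoothness.} Say that a point $p \in V$ \textbf{supports} a word if each letter of the word has an attached variable which is non-zero at $p$. Let $W \subseteq V^\circ$ be the open set of points which support an admissible word of length $r$. We claim that
\begin{equation} \label{eqn: inside W} \widehat{X} \cap V^\circ \subseteq W. \end{equation}
Take $p \in V^\circ \setminus W$, and choose a longest admissible word supported by $p$, say of length $l-1<r$. Since $p \in V^\circ$ it extends to a word $w$ of length $l$ supported by $p$. Then $w$ is forbidden and $m_w(p) \neq 0$. Every other monomial of $F_w$ vanishes at $p$, because its $l$ exponents are positive and $p$ supports no admissible word of length $l$. Hence $F_w(p) \neq 0$, which proves \eqref{eqn: inside W}.

Prefixes of admissible words are admissible, so each equation is a general member of a linear system with no base points on $W$. By Bertini's theorem and \eqref{eqn: inside W}, the scheme $\widehat{X} \cap V^\circ$ is smooth of codimension $c'$ at each of its points. The same then holds for $X \subseteq Z$.

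\smallskip
\emph{Step 3: the Picard group.} The scheme $\widehat{X}$ contains the origin, and each of its components has codimension at most $c'$ in $V$. On the other hand $V \setminus V^\circ$ has codimension at least $c'+4$. So every component meets $V^\circ$. It follows that $\widehat{X}$ is a complete intersection, and that $\widehat{X} \setminus V^\circ$, which contains its singular locus, has codimension at least $4$ in it. By Serre's criterion $\widehat{X}$ is normal.

For $q \gg 0$ the cocharacter $\sum_l q^l f_l$ has positive weight on every variable. Thus $\widehat{X}$ is a weighted cone, so it is connected and therefore integral. By (F1) and (F2) its coordinate ring is factorial, and by the grading its units are constant. Consequently $\widehat{X} \cap V^\circ$ has trivial Picard group and only constant units.

Line bundles on $X$ are the same as $T$-linearised line bundles on $\widehat{X} \cap V^\circ$. These are trivial as line bundles, and as the units are constant the linearisations of the trivial bundle are classified by the characters of $T$. Hence $X$ is connected and $M \cong \Pic(X)$.

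\smallskip
\emph{Step 4: the nef cone.} For $D \in \sigma \cap M$, the admissible monomials of length $r$ and degree $D$ have no common zero on $W$. By \eqref{eqn: inside W} the bundle $\OO_X(D)$ is globally generated. So every class in $\sigma$ is nef.

Conversely, fix $u \in U$ of level $k$. We construct a curve in $X$ whose class is a positive multiple of $u$. Set all variables attached to non-blank letters of level at most $k$ equal to zero. For $l=1,\ldots,k-1$ in turn, choose a non-zero value $\xi_l$ of $x_l$ such that the equations of length $l$ vanish at $(\xi_1,\ldots,\xi_l)$. This is possible: there are at most $c'<n_l$ such equations, and one of degree $D$ is homogeneous of degree $D(f_l)>0$ in $x_l$.

For each $l>k$ use (V3) to choose a variable $z_l$ of level $l$ whose degree vanishes on $u$. Define $\varphi \colon \CC^{n_k} \setminus 0 \to V^\circ$ by sending $\xi$ to the point with
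\[ x_l = \xi_l \quad (l<k), \qquad x_k = \xi, \qquad z_l = 1 \quad (l>k), \]
and all other coordinates zero. Since $\pi_k(u)=f_k$, the cocharacter $u$ has weight $1$ on $x_k$ and weight $0$ on the other displayed variables. Therefore $\varphi(\lambda \xi) = u(\lambda) \cdot \varphi(\xi)$, and $\varphi$ descends to a morphism
\[ \PP^{n_k-1} \to Z \]
under which $\OO(D)$ pulls back to $\OO(D(u))$.

The equations of length less than $k$ pull back to zero. An equation of length $l \geqslant k$ and degree $D$ pulls back to a form of degree $D(u)$, which is positive because $\pi_l(u) \in C_l \setminus 0$. So the preimage of $X$ has dimension at least $n_k-1-c'>0$, and contains a curve $B$. For every $D \in M$ the pullback of $\OO_X(D)$ to $B$ has degree $D(u)\deg B$.

Thus a nef class is non-negative on $U$, and so lies in $\sigma$. Likewise a numerically trivial class vanishes on $U$, and so is zero. This proves (1) and (2).

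\smallskip
\emph{Step 5: the canonical class.} By adjunction, (3) holds with
\[ \delta = \sum_{l=1}^r \sum_{a \in A_l \setminus \{*\}} d_{l,a} - \sum_{w \text{ forbidden}} D_w, \qquad b = \sum_{l=1}^r (|A_l|-1) - c - r. \]
Neither depends on $n_1,\ldots,n_r$.
\end{proof}

\begin{example} \label{ex: square} Let $C \subseteq \R^3$ be the cone over a quadrilateral generated by
\[ (1,0,-1), \quad (1,-1,0), \quad (0,1,0), \quad (0,0,1). \]
Give the blank letters the degrees $e_1,e_2,e_3$. Add a letter $y \in A_2$ of degree $e_1+e_2$ and a letter $z \in A_3$ of degree $e_1+e_3$. The only word violating (V1) is $w=(*,y,z)$, for which $\gamma_1(w)=(1,-1,-1)$. Declaring all other words admissible gives a vocabulary, since $yz$ has degree $(2,1,1) \in \sigma^\circ$. The manifold $X$ is the hypersurface
\[ yz + y \, G(x_1,x_3) + z \, G'(x_1,x_2) + H(x_1,x_2,x_3) = 0, \]
where $G$ and $G'$ are general bilinear forms and $H$ is a general form of multidegree $(2,1,1)$. Here $-K_X = (n_1,n_2,n_3)$, which is ample precisely when $n_1 > \max(n_2,n_3)$.
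\end{example}

\section{Universality} \label{sec: universality}

\noindent We now construct a vocabulary for an arbitrary cone. Section~\ref{sec: echelon} reduces to echelon presentations, and Section~\ref{sec: separation} produces the functionals from which the degrees are built. The vocabulary itself appears in Section~\ref{sec: construction}. We deduce the geometric statements in Sections~\ref{sec: Fano} and~\ref{sec: variations}.

\subsection{Echelon form} \label{sec: echelon} This is the only step in which the lattice changes.

\begin{lemma} \label{lem: echelon} Every proper cone $C \subseteq N_\R$ has an echelon presentation with respect to some lattice $N' \subseteq N_\Q$ containing $N$.
\end{lemma}

\begin{proof} Choose a complete flag of faces $C = G_0 \supsetneq G_1 \supsetneq \cdots \supsetneq G_r = 0$ and rational vectors $h_k \in G_{k-1} \setminus G_k$. Then $h_{k+1},\ldots,h_r$ is a basis for the span of $G_k$. As $G_k$ is a facet of $G_{k-1}$, every element of $G_{k-1} \setminus G_k$ has positive $h_k$-coordinate. So each extremal ray of $C$ has a generator of the form
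\[ u = h_k + \sum_{l>k} a_l h_l, \qquad a_l \in \Q, \]
and every value of $k$ occurs. Let $q$ be a positive integer which clears the denominators of all the $a_l$ and satisfies $qN \subseteq \sum_k \Z h_k$. Let $N'$ be the lattice with basis $f_k = q^{-k}h_k$. It contains $N$, and
\[ q^{-k} u = f_k + \sum_{l>k} q^{l-k} a_l f_l \]
is a monic vector of $N'$ of level $k$.
\end{proof}

\subsection{Separating the generators} \label{sec: separation} Fix an echelon presentation $U$ of $C$. Put $\theta_0=0$, and for $1 \leqslant l \leqslant r$ choose
\[ \theta_l \in \sigma_l^\circ \cap (e_l + M_{l-1}) \]
which is injective on the finite set $\pi_l(U)$.

Such a choice exists. We take $\theta_1=e_1$. For $l>1$ the set $\sigma_l^\circ \cap (e_l+M_{l-1})$ is non-empty by Lemma~\ref{lem: large t}(2), and is stable under adding lattice points of $\sigma_{l-1}^\circ$. It is therefore Zariski dense in $e_l+(M_{l-1})_\R$, whereas injectivity fails only on finitely many proper affine subspaces.

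We now extend each generator of level $k$ to a section of the projection $C \to C_k$.

\begin{proposition} \label{prop: sections} There are linear maps $s_u \colon N_{k(u)} \to N$, for $u \in U$, with the following properties. Write $k=k(u)$, and for $k \leqslant l \leqslant r$ define
\[ \tau_{l,u} = \theta_l - \theta_l \circ s_u \circ \pi_k \in M_l. \]
\begin{enumerate}
\item We have $\pi_k \circ s_u = \mathrm{id}$, $s_u(f_k)=u$ and $s_u(C_k) \subseteq C$.
\item If $u,v \in U$ both have level less than $l$, then one of the following holds:
\begin{enumerate}
\item $\tau_{l,u} \circ s_v$ is positive on $C_{k(v)} \setminus 0$;
\item $k(u)=k(v)$ and $\pi_l \circ s_u = \pi_l \circ s_v$;
\item $\tau_{l,u} \circ s_v$ is negative on $C_{k(v)} \setminus 0$.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof} Let $G_k \subseteq C$ be the cone generated by the elements of $U$ of level greater than $k$, and let $g_k$ be the sum of these elements. Since every level occurs, $G_k$ spans $\ker \pi_k$, and $g_k$ lies in its relative interior. Note that $\theta_l(g_k)>0$ for $l>k$. For $u$ of level $k$ define
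\[ s_u(\gamma) = \gamma + \theta_k(\gamma)(u-f_k) + R_k \, \theta_{k-1}(\gamma) \, g_k. \]
The positive integers $R_1,\ldots,R_r$ are chosen in this order. The argument below imposes finitely many lower bounds on each, depending only on the earlier ones.

The first two identities in (1) are immediate. It remains to consider a standard generator $\gamma=\pi_k(v)$ of $C_k$ with $k(v)<k$. Here $\theta_{k-1}(\gamma)>0$, and $s_u(\gamma)-v$ is the sum of $R_k\theta_{k-1}(\gamma)g_k$ and a vector of $\ker\pi_k$ independent of $R_k$. So $s_u(\gamma) \in v+G_k \subseteq C$ for $R_k$ large.

For (2), put $k=k(u)$ and $j=k(v)$. We compare the two levels.

Suppose $j=k$. Then
\[ \tau_{l,u}(s_v(\gamma)) = \theta_l\big(s_v(\gamma)-s_u(\gamma)\big) = \theta_k(\gamma)\,\theta_l(v-u). \]
If $\theta_l(v-u) \neq 0$ we obtain (a) or (c). Otherwise $\pi_l(u)=\pi_l(v)$ by the choice of $\theta_l$, and we obtain (b).

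Suppose $j<k$. Let $\gamma$ be a standard generator of $C_j$ and put $p=s_v(\gamma)$. This vector lies in $C$ and does not depend on $R_k$. Since $\pi_j(p)=\gamma \neq 0$ we have $\theta_{k-1}(p)>0$. Now
\[ \tau_{l,u}(p) = -R_k\,\theta_{k-1}(p)\,\theta_l(g_k) + (\text{terms independent of } R_k), \]
which is negative for $R_k$ large. We obtain (c).

Suppose $j>k$. The functional $\tau_{l,u}$ agrees with $\theta_l$ on $\ker \pi_k$, which contains $v$ and $g_j$. So $\tau_{l,u}(s_v(f_j))=\theta_l(v)>0$. Any other standard generator $\gamma$ of $C_j$ has $\theta_{j-1}(\gamma)>0$, and
\[ \tau_{l,u}(s_v(\gamma)) = R_j\,\theta_{j-1}(\gamma)\,\theta_l(g_j) + (\text{terms independent of } R_j), \]
which is positive for $R_j$ large. We obtain (a).
\end{proof}

We treat the blank letter as a generator of level zero, by setting
\[ k(*)=0, \qquad s_*=0, \qquad \tau_{l,*}=\theta_l. \]
For every $a \in U \cup \{*\}$ the definitions then give
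\begin{equation} \label{eqn: tau} \tau_{l,a} \circ s_a = 0, \qquad \tau_{k(a),a}=0, \qquad \tau_{l,a} \in e_l+M_{l-1} \text{ for } l>k(a). \end{equation}
Alternative (c) will be the source of all the equations, through the following lemma.

\begin{lemma} \label{lem: eta} Suppose that $(l,u,v)$ satisfies alternative \textup{(c)} of Proposition~\ref{prop: sections}. Then there is a functional $\eta_{l,u,v} \in (M_l)_\Q$ such that
\[ \eta_{l,u,v} \circ s_v = 0, \qquad \eta_{l,u,v}(f_l)>0, \qquad \eta_{l,u,v}-\tau_{l,u} \in \sigma_l^\circ. \]
\end{lemma}

\begin{proof} Put $j=k(v)$, and for a rational number $\varepsilon>0$ consider
\[ \alpha = -\tau_{l,u} \circ s_v \circ \pi_j + \varepsilon\,\tau_{l,v}. \]
By (c), the first term is positive on the standard generators of $C_l$ of level at most $j$. On the remaining standard generators it vanishes, while $\tau_{l,v}$ agrees with $\theta_l$ and so is positive. Hence $\alpha \in \sigma_l^\circ$ for $\varepsilon$ small. Take $\eta_{l,u,v}=\tau_{l,u}+\alpha$. By \eqref{eqn: tau} it vanishes on the image of $s_v$ and takes the value $1+\varepsilon$ on $f_l$.
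\end{proof}

\subsection{Main construction} \label{sec: construction} We can now prove the combinatorial form of universality.

\begin{theorem} \label{thm: vocabulary} Every echelon presentation admits a vocabulary.
\end{theorem}

\begin{proof} \emph{The alphabet.} Define
\[ A_l = \{*\} \cup \{u \in U : k(u)<l\}, \qquad d_{l,a} = \tau_{l,a} - t_l\,\tau_{l-1,a}, \]
where $t_1=1$ and the positive integers $t_2,\ldots,t_r$ will be chosen in order. By \eqref{eqn: tau} we have $d_{l,a} \in e_l+M_{l-1}$ and
\begin{equation} \label{eqn: d kills s} d_{l,a} \circ s_a = 0. \end{equation}
In particular $d_{l,u}(u)=0$, so (V3) holds.

\smallskip
\emph{The admissible words.} Call a vector $\gamma \in N_l$ \textbf{$l$-steep} if it lies in $C_l$ and the following finitely many functionals are positive on it: the $\tau_{l,a}$ for $a \in A_l$, and the $\eta_{l,u,v}$ of Lemma~\ref{lem: eta} (one fixed choice for each pair $u,v$ satisfying (c)). This notion does not depend on the $t_i$. All these functionals are positive on $f_l$, so $f_l$ is $l$-steep. Together with Lemma~\ref{lem: large t}(1), this also shows:
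\begin{equation} \label{eqn: steep} \text{if } \gamma \in C_l \cap N_l \text{ then } \gamma+tf_{l+1} \text{ is $(l+1)$-steep for all integers } t \gg 0. \end{equation}

Let $w$ be a word of length $l \geqslant 1$ and let $v \in A_l$. We say that $w$ has \textbf{type} $v$ if:
\begin{enumerate}
\item[(T1)] $\gamma_i(w) \in \pi_l(s_v(C_{k(v)}))$ for $i \leqslant k(v)$;
\item[(T2)] $\gamma_i(w)$ is $l$-steep for $i>k(v)$;
\item[(T3)] either $v=*$, or $w_i \neq *$ for all $i>k(v)$.
\end{enumerate}
Declare a word admissible if each of its non-empty prefixes, including the word itself, has a type. Since $s_v(C_{k(v)}) \subseteq C$, condition (V1) holds. The only word of length one is $(*)$, and it has type $*$.

\smallskip
\emph{Adding a letter.} Suppose $t_1,\ldots,t_l$ have been chosen, with $1 \leqslant l<r$. Let $w$ be an admissible word of length $l$ and type $v$, let $a \in A_{l+1}$, and put $w'=(w,a)$. Abbreviate
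\[ j=k(v), \qquad \gamma_i=\gamma_i(w), \qquad \gamma_i'=\gamma_i(w'), \qquad t=t_{l+1}. \]
We claim that for $t \gg 0$, either $w'$ has a type or it satisfies the conclusion of (V2).

The vector $\gamma'_{l+1}=f_{l+1}$ is always $(l+1)$-steep. For $i \leqslant l$, the vector $\gamma_i'$ is the unique lift of $\gamma_i$ to $N_{l+1}$ on which $d_{l+1,a}$ vanishes. Explicitly,
\[ \gamma_i' = \gamma_i + \big( t\,\tau_{l,a}(\gamma_i) - \tau_{l+1,a}(\gamma_i) \big) f_{l+1}. \]
By \eqref{eqn: steep} and \eqref{eqn: d kills s} respectively, we obtain two rules.
\begin{enumerate}
\item[(R1)] If $\tau_{l,a}(\gamma_i)>0$ then $\gamma_i'$ is $(l+1)$-steep for $t \gg 0$.
\item[(R2)] If $\gamma_i = \pi_l(s_a(\gamma))$ then $\gamma_i' = \pi_{l+1}(s_a(\gamma))$.
\end{enumerate}

Suppose first that $k(a)=l$. Then $a \neq *$, and $\gamma_i=\pi_l(s_a(\gamma_i))$ with $\gamma_i \in C_l$ for all $i \leqslant l$. By (R2) the word $w'$ has type $a$.

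From now on $k(a)<l$, so that $a \in A_l$. By (T2) we have
\begin{equation} \label{eqn: positive tail} \tau_{l,a}(\gamma_i)>0 \quad \text{for } j<i \leqslant l. \end{equation}
By Proposition~\ref{prop: sections}, applied to $(l,a,v)$ when neither letter is blank, the following cases are exhaustive.

\smallskip
\emph{Case 1: $a=*$, or $v=*$, or alternative \textup{(a)} holds.} Then $\tau_{l,a}(\gamma_i)>0$ also for $i \leqslant j$. Indeed, if $a=*$ this is because $\theta_l \in \sigma_l^\circ$; if $v=*$ there are no such $i$; and under (a) it follows from (T1). By (R1) the word $w'$ has type $*$ for $t \gg 0$.

\smallskip
\emph{Case 2: alternative \textup{(b)} holds.} Then $k(a)=j$ and $\pi_l \circ s_a=\pi_l \circ s_v$. Rule (R2) applies for $i \leqslant j$, and by \eqref{eqn: positive tail} rule (R1) applies for $j<i \leqslant l$. The letters $w_{j+1},\ldots,w_l,a$ are not blank. So $w'$ has type $a$ for $t \gg 0$.

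\smallskip
\emph{Case 3: alternative \textup{(c)} holds.} Put $\eta=\eta_{l,a,v}$. It vanishes on $\gamma_i$ for $i \leqslant j$ by (T1), and is positive on $\gamma_i$ for $i>j$ by (T2). By \eqref{eqn: expansion}, $\eta$ is a positive rational combination of the degrees of $w_{j+1},\ldots,w_l$, and by (T3) these letters are not blank. Neither is $a$. Finally
\[ d_{l+1,a} + t\eta = \tau_{l+1,a} + t(\eta-\tau_{l,a}) \]
belongs to $\sigma_{l+1}^\circ$ for $t \gg 0$, by Lemmas~\ref{lem: eta} and~\ref{lem: large t}(2). So $w'$ satisfies the conclusion of (V2).

\smallskip
This proves the claim. There are finitely many triples $(w,v,a)$, so a single value of $t_{l+1}$ works for all of them. Every forbidden word is of the form $w'$ and has no type, so (V2) holds. By Case~1 the blank words are admissible, and the proof is complete.
\end{proof}

\subsection{Fano manifolds} \label{sec: Fano} It remains to choose the number of repetitions. We first give the statement which keeps track of the lattice.

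\begin{theorem} \label{thm: integral} Suppose that $C$ has an echelon presentation with respect to $N$. Then there is a class $\kappa_0 \in \sigma^\circ \cap M$ such that, for every $\kappa \in \kappa_0+(\sigma \cap M)$, there is a Fano manifold $X$ with
\[ \big(\Pic(X),\ \Nef(X),\ -K_X\big) \cong (M,\sigma,\kappa). \]
As $\kappa$ varies, $\dim X$ takes every sufficiently large value.
\end{theorem}

\begin{proof} Take a vocabulary from Theorem~\ref{thm: vocabulary}, and let $c,\delta,b$ be as in Proposition~\ref{prop: geometry}. Let $\gamma_1,\ldots,\gamma_r$ be the basis of $N$ attached to the blank word. This word is admissible, so $\gamma_l \in C \setminus 0$. Hence we can choose $\kappa_0 \in \sigma^\circ \cap M$ with $(\kappa_0-\delta)(\gamma_l) \geqslant c+5$ for all $l$. Given $\kappa$, apply Proposition~\ref{prop: geometry} with
\[ n_l = (\kappa-\delta)(\gamma_l) \geqslant c+5. \]
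By \eqref{eqn: expansion} we have $-K_X=\kappa$. This lies in the interior of $\Nef(X)=\sigma$, so $X$ is Fano by Kleiman's criterion.

We have $\dim X = b+(\kappa-\delta)(\gamma)$, where $\gamma=\sum_l \gamma_l$ is a primitive vector of $C$. Since $\sigma \cap M$ generates $M$, its values on $\gamma$ form a monoid of non-negative integers which generates $\Z$ as a group. Such a monoid contains all sufficiently large integers.
\end{proof}

\begin{theorem}[Theorem~\ref{intro: Fano}] \label{thm: Fano} Let $\sigma \subseteq M_\R$ be a proper cone and let $\rho$ be a rational ray through its interior. There is a Fano manifold $X$ and an isomorphism $N^1(X)_\Q \cong M_\Q$ under which $\Nef(X)=\sigma$ and $-K_X \in \rho$. If $\rho$ is not prescribed, such an $X$ exists in every sufficiently large dimension.
\end{theorem}

\begin{proof} By Lemma~\ref{lem: echelon}, after replacing $M$ by a sublattice of finite index we may apply Theorem~\ref{thm: integral}. Every sufficiently long lattice vector on $\rho$ belongs to $\kappa_0+\sigma$.
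\end{proof}

\begin{remark} The proof shows that the Fano index of $X$ can be made arbitrarily large, with both $\sigma$ and $\rho$ fixed.
\end{remark}

\subsection{Variations: other canonical classes, other cones} \label{sec: variations} By a \textbf{Calabi--Yau manifold} we mean a simply connected manifold $Y$ of dimension at least $3$, with trivial canonical bundle and $H^i(Y,\OO_Y)=0$ for $0<i<\dim Y$. Its K\"ahler cone is the interior of its nef cone.

\begin{theorem}[Theorem~\ref{intro: CY}] \label{thm: CY} Up to rational linear isomorphism, every proper cone is the nef cone of a Calabi--Yau manifold, and of a canonically polarised manifold, in every sufficiently large dimension.
\end{theorem}

\begin{proof} Construct $X$ as above, with $-K_X=\kappa$ and $\dim X \geqslant 4$, together with the divisor $X_0$ of Proposition~\ref{prop: geometry}. Then $\Nef(X_0)=\sigma$ and $K_{X_0}=D_0-\kappa$. Taking $D_0=2\kappa$ makes $K_{X_0}$ ample.

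Taking $D_0=\kappa$ makes $K_{X_0}$ trivial. Fano manifolds are simply connected, hence so is $X_0$ by the Lefschetz hyperplane theorem. The required vanishing follows from the sequence
\[ 0 \to \OO_X(K_X) \to \OO_X \to \OO_{X_0} \to 0 \]
by Kodaira vanishing and Serre duality.
\end{proof}

\begin{remark} The Calabi--Yau case can also be deduced from the Fano case through Koll\'ar's theorem that a smooth anticanonical divisor in a Fano manifold of dimension at least $4$ has the same cone of curves as the ambient manifold \cite[Appendix]{Borcea}.
\end{remark}

\begin{remark}[Effective cones] The corresponding problem for effective cones is much easier, and needs no equations. Apply Lemma~\ref{lem: echelon} to a proper cone $E \subseteq M_\R$ and reverse the order of the basis. Then each generator of $E$ lies in some $e_l+M_{l-1}$. Attaching at least two variables to every generator gives a tower as in Section~\ref{sec: towers}. Its effective cone is $E$, and its nef cone does not depend on the multiplicities. An ample class lies in the interior of $E$, so some multiple of it is a combination of the generators with integer coefficients at least $2$. With these coefficients as multiplicities, the tower is Fano.
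\end{remark}

\section{Rays and lattices}

\noindent We close with two special families of cones, for which we can say more about the dimension and about the lattice respectively.

\subsection{Polygons} The constants in Section~\ref{sec: universality} were chosen with no regard for economy. In rank three we can write down a small vocabulary by hand, extending Example~\ref{ex: square}.

\begin{theorem}[Theorem~\ref{intro: polygons}] \label{thm: polygons} For every $k \geqslant 4$ there is a Fano manifold of Picard number three and dimension $O(k^4)$ with exactly $k$ extremal rays.
\end{theorem}

\begin{proof} Put $m=k-3$ and let $C \subseteq \R^3$ be generated by $f_2$, $f_3$ and
\[ u_h = (1,-h,h^2-m^2), \qquad h=0,\ldots,m. \]
This is an echelon presentation. The vectors $f_2,f_3$ span the face $\{e_1=0\}$. The slice $\{e_1=1\}$ is the sum of the positive quadrant and the convex hull of $m+1$ points on a strictly convex decreasing arc. So all $k$ generators are extremal.

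Let $A_1=\{*\}$ and $A_2=A_3=\{0,\ldots,m\}$, with degrees
\[ d_{1,*}=(1,0,0), \qquad d_{2,j}=(j,1,0), \qquad d_{3,i}=(m^2-i^2,0,1). \]
The blank letters are $0 \in A_2$ and $m \in A_3$. Declare all words admissible except the words $(*,j,i)$ with $j>i$.

For $w=(*,j)$ the dual basis is $\pi_2(u_j),f_2$. For $w=(*,j,i)$ it is
\[ u_i+(i-j)f_2, \quad f_2, \quad f_3. \]
This gives (V1). Condition (V3) holds since $d_{2,h}(u_h)=d_{3,h}(u_h)=0$ and $d_{3,m}(f_2)=0$. If $j>i$ then neither letter is blank, and we take
\[ D_{ij} = (2i+1)\,d_{2,j}+d_{3,i}. \]
This is positive on $f_2$ and $f_3$, and
\[ D_{ij}(u_h) = (2i+1)(j-h)+h^2-i^2 \geqslant (h-i)(h-i-1)+2i+1>0. \]
So (V2) holds, and we have a vocabulary with $c=\binom{m+1}{2}$ forbidden words.

Use the $D_{ij}$ as the degrees of the equations in Proposition~\ref{prop: geometry}. Then
\[ -K_X = (\kappa_1,\kappa_2,\kappa_3) = (n_1,n_2,n_3)+\delta, \]
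where the three coordinates of $\delta$ are $O(m^4)$, $O(m^3)$ and $O(m^2)$. Choose $n_2=O(m^3)$ and $n_3=O(m^2)$, both at least $c+5$, so that $\kappa_2,\kappa_3>0$. Then choose $n_1=O(m^4)$, also at least $c+5$, so that $\kappa_1>m\kappa_2+m^2\kappa_3$. Now $-K_X$ is positive on every generator of $C$, and $\dim X=O(m^4)$.
\end{proof}

\subsection{Toric monoids} Not every cone has an echelon presentation in its given lattice: in rank two, only the unimodular cones do. However, every toric monoid becomes accessible after raising the rank by one.

\begin{theorem}[Theorem~\ref{intro: monoids}] \label{thm: monoids} Let $P=\sigma \cap M$ be a toric monoid of rank $r$. There is a Fano manifold $X$ of Picard number $r+1$ and an elementary contraction $X \to Y$ such that the monoid of nef line bundles on $Y$ is isomorphic to $P$.
\end{theorem}

\begin{proof} Choose lattice vectors $v_1,\ldots,v_m$ generating $C=\sigma^\vee$. Choose also a basis $h_1,\ldots,h_r$ of $N$ contained in $C$, for instance from a unimodular subdivision of $C$. Let $\widetilde{C} \subseteq \R \oplus N_\R$ be the cone generated by
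\[ (1,0), \qquad (0,h_1),\ldots,(0,h_r), \qquad (1,v_1),\ldots,(1,v_m). \]
The first $r+1$ vectors form a basis of $\Z \oplus N$, with respect to which all the listed vectors are monic. So $\widetilde{C}$ is proper and this is an echelon presentation. Theorem~\ref{thm: integral} gives a Fano manifold $X$ with $\Pic(X)=\Z \oplus M$ and $\Nef(X)=\widetilde{C}^\vee$.

The face of $\widetilde{C}^\vee$ orthogonal to $(1,0)$ is $0 \times \sigma$. This is a facet, so $(1,0)$ spans an extremal ray. Let $X \to Y$ be its contraction. By \cite[Theorem~3.7]{KM}, pullback identifies $\Pic(Y)$ with the group $0 \oplus M$ of line bundles of degree zero on the ray. A line bundle on $Y$ is nef if and only if its pullback is, so the nef line bundles on $Y$ form the monoid $\sigma \cap M$.
\end{proof}

\end{document}
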